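# The time–space complexity of algebraic algorithms for square matrix multiplication

Claude

*Autonomous unpublished manuscript*

## Abstract

A lower bound with optimal exponent is established on the number of multiplications needed to multiply two $n\times n$ matrices using $S=n^\sigma$ work registers and a write-only output. Over every field, every algebraic algorithm performs at least $\frac16 n^{\tau(\sigma)}$ multiplications, where
$$\tau(\sigma)=2-\sigma+\omega(\sigma/2,\,1,\,\sigma/2)$$
and $\omega(\cdot,\cdot,\cdot)$ is the exponent of rectangular matrix multiplication. Conversely, $n^{\tau(\sigma)+o(1)}$ multiplications suffice. In particular, the running time is at least $\frac16 n^\omega (n^2/S)^{1/4}$. Thus time $n^{\omega+o(1)}$ requires space $n^{2-o(1)}$, whatever the value of $\omega$. The classical tradeoff $T^2S=\Omega(n^6)$ gives only $n^{6-2\omega-o(1)}$.

The bound also covers algorithms that modify their input and later restore it, and algorithms with unlimited catalytic memory. In each of these two models, $\tau(\sigma)$ is the exact exponent of the total running time for all $0<\sigma\le2$. With a read-only input and no catalytic memory, it is the exact exponent of the total time on an interval $[\sigma_0,2]$ with $\sigma_0<2$. In that model we also improve the upper bound $n^{3+o(1)}/S^{3/8}$ for all $0<\sigma<2$.

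The proof cuts a computation into segments and applies an information-flow argument to the quadratic parts of the computed values. It then shows that every $K$-dimensional space of linear combinations of entries of the product is as hard, in the exponent, as a $\sqrt K\times\sqrt K$ block. Divisions, branching and matrix inversion are treated as well.

## 1 Introduction

Working memory limits the size of the problems that a machine can solve, and an algorithm that saves operations often pays for them in storage. Matrix multiplication is a basic example. The definition can be evaluated with a constant number of registers, while the usual implementations of Strassen's algorithm [20] and its successors keep $\Theta(n^2)$ intermediate values.

This paper studies the number of operations needed when only $S$ field elements can be stored and an entry of the result, once released, cannot be read back. The central question is whether fast matrix multiplication needs its quadratic workspace: can time $n^{\omega+o(1)}$ be reached in space $n^{2-\varepsilon}$?

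The known time–space tradeoffs do not decide this. They count accesses to the input, and for that measure they are already tight, so a stronger bound has to account for the arithmetic. The obstacle is that the arithmetic cost is unknown even with unlimited space. We avoid it by extracting, from any algorithm that uses little space, a bilinear algorithm for a rectangular product.

**Previous and Related Work:** Grigoriev [13] introduced the flow method and obtained $TS=\Omega(n^3)$ for straight-line matrix multiplication. Ja'Ja' [14] studied further algebraic problems and proved $TS=\Omega(n^4)$ for inversion. Yesha [25] treated matrix multiplication on general sequential machines. Abrahamson [1] proved $T^2S=\Omega(n^6)$ for branching programs, and a flow proof of this bound for straight-line programs appears in Savage's book [18, §10.5]. Beame, Kornerup and Whitmeyer [4] extended it to quantum queries. For arithmetic time, the best lower bound we know of is therefore
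$$T=\Omega\big(\max\{n^\omega,\ n^3/\sqrt S\}\big).\tag{1}$$
The I/O lower bounds for fast multiplication in [3, 6] address a different question, since they fix the algorithm and count memory transfers.

The standard upper bound splits the matrices into square blocks that fit in memory. This *blocking* algorithm takes time $n^{3+o(1)}/S^{(3-\omega)/2}$. OpenAI [17] recently proved $\omega\le9/4$ over $\mathbb C$. Uznański [23] derived rectangular bounds by the same method, and Amanov, van den Berg and Zuiddam [2] proved these bounds over every field. Blocking thus gives $n^{3+o(1)}/S^{3/8}$. A lower bound that would imply $\omega>2$ has also been claimed, as reported in the introduction of [26]. Nothing below depends on that claim.

Access to the output matters. Dumas and Grenet [12] run any recursive bilinear algorithm with $O(1)$ extra field elements if the output is readable and the input may be modified and restored. Morrison Orozco, Sheffield and Williams [16] reach time $n^{\omega+o(1)}$ with logarithmic clean space, using catalytic memory and two additive passes over the output. They also show that the classical tradeoff for sorting survives catalytic memory when there is only one pass.

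**Our results:** Theorem 4 shows that every algorithm with $S=n^\sigma$ registers performs at least $n^{\tau(\sigma)}/6$ multiplications. The algorithm may recompute values, borrow its input cells, and use any amount of catalytic memory. The bound is always at least as strong as (1). If $\omega>2$, it is polynomially stronger for $\frac{6-2\omega}{2\omega-3}<\sigma<2$. If $\omega=2$, blocking leaves no room for a polynomial improvement. In either case, Corollary 5 shows that time $n^{\omega+o(1)}$ requires space $n^{2-o(1)}$.

Theorems 7 and 8 give matching algorithms.

| Model | Cost measure | Exponent is exactly $\tau(\sigma)$ for |
|---|---|---|
| restorable input | total time | $0<\sigma\le2$ |
| read-only input, catalytic memory | total time | $0<\sigma\le2$ |
| read-only input | multiplications | $0<\sigma\le2$ |
| read-only input | total time | $\sigma_0\le\sigma\le2$, for some $\sigma_0<2$ |

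With the current rectangular bounds, $\tau(\sigma)\le3-\sigma/2+\sigma^2/16$. Our read-only algorithm attains this numerical exponent for $\sigma\ge1.68$, and runs in time $n^{3+o(1)}/S^{0.395}$ for smaller $\sigma$. We do not determine the total time in the read-only model for $\sigma<\sigma_0$.

The lower bound uses Grigoriev's division of a computation according to its outputs [13, 18] and Strassen's passage to homogeneous parts [21]. It then needs to find a full matrix product inside an arbitrary subspace of the outputs (Lemma 2). Closely related compression arguments appear in Schönhage's work on partial matrix multiplication [19], in Strassen [22, Proposition 6.4], in the study of concise tensors by Briët et al. [8], and in the entanglement combing of Yang and Eisert [24]. We give a direct proof of the form we need. The algorithms use the in-place accumulation of [12], the cancellation identity of [5, 9], and a two-level evaluation of tensor powers similar to the split Yates algorithm of Björklund and Kaski [7].

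**Paper organization:** Section 2 fixes notation, and Section 3 defines the classes of algorithms. Section 4 analyzes one segment of a computation. Section 5 bounds the rank of the partial products that a segment computes. Section 6 proves the lower and upper bounds. The technical lemmas are proved in the appendices.

## 2 Preliminaries

Fix a field $\mathbb F$. The *rank* of a space of bilinear forms in the entries of $A$ and $B$ is the least $r$ such that the space lies in the span of $r$ products $u(A)v(B)$ of linear forms. We write $R(a,b,c)$ for the rank of the span of the entries of $AB$, where $A$ is $a\times b$ and $B$ is $b\times c$. For real $x,y,z\ge0$, let
$$\omega(x,y,z)=\inf\{t: R(\lceil q^x\rceil,\lceil q^y\rceil,\lceil q^z\rceil)=O(q^t)\},\qquad \omega=\omega(1,1,1).$$

We use the following standard facts [10, 15]. The function $\omega(x,y,z)$ is symmetric, nondecreasing, positively homogeneous and subadditive, hence convex. It satisfies $x+y\le\omega(x,y,z)\le x+y+z$. For real $a,b,c\ge1$, put
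$$\rho(a,b,c)=q^{\,\omega(\log_q a,\ \log_q b,\ \log_q c)},$$
which does not depend on $q>1$. Since rank is submultiplicative, $R(a,b,c)\ge\rho(a,b,c)$ for integer arguments. The listed properties give, for $t,\alpha,\beta,\gamma\ge1$,
$$\begin{aligned}
\rho(a^t,b^t,c^t)&=\rho(a,b,c)^t,\\
\rho(a,b,c)&\ge\rho(\sqrt{ac},b,\sqrt{ac}),\\
\rho(\alpha a,\beta b,\gamma c)&\le\alpha\beta\gamma\,\rho(a,b,c).
\end{aligned}\tag{2}$$

For numerical bounds we use the case $(a,b,c)=(1,x,x)$ of [2, Theorem 1.2]: over every field,
$$\omega(x,1,x)\le1+x+x^2/4\qquad(0<x\le1).\tag{3}$$
At $x=1$ this is $\omega\le9/4$.

**The tradeoff exponent:** For $0\le\sigma\le2$, let $\tau(\sigma)=2-\sigma+\omega(\sigma/2,1,\sigma/2)$. For $S=n^\sigma$ we then have
$$n^{\tau(\sigma)}=\frac{n^2}{S}\,\rho(\sqrt S,n,\sqrt S).\tag{4}$$
The function $\tau$ is continuous and nonincreasing, with $\tau(0)=3$ and $\tau(2)=\omega$.

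For $0\le x\le1$, the exponent $\omega(x,1,x)$ is at least $1+x$. It is at least $(1+2x)\omega/3$ by symmetry and convexity, and at most $x\omega+1-x$ by subadditivity. Hence
$$\max\Big\{3-\frac\sigma2,\ \ \omega+(2-\sigma)\Big(1-\frac\omega3\Big)\Big\}\ \le\ \tau(\sigma)\ \le\ 3-\frac{\sigma(3-\omega)}2.\tag{5}$$

## 3 Space-bounded matrix multiplication algorithms

A *program* operates on $S$ *work registers*, initially zero, and $N$ *borrowed cells*, which initially hold distinct indeterminates. Of these cells, $2n^2$ hold the entries of $A$ and $B$. The others, if there are any, are *catalytic*. Registers and cells are both called *locations*.

The program is a finite sequence of instructions of the forms
$$x\leftarrow\alpha y+\beta z+\gamma,\qquad x\leftarrow y\cdot z,\qquad \text{output } y \text{ as entry }(i,j).$$
Here $x,y,z$ are locations, not necessarily distinct, and $\alpha,\beta,\gamma\in\mathbb F$.

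The program *multiplies $n\times n$ matrices* if the following hold as identities of polynomials:

- Each entry $(i,j)$ is output exactly once, with value $(AB)_{ij}$. The order of the outputs is arbitrary.
- At the end, every borrowed cell holds its initial indeterminate.

Its *time* $T$ is the number of instructions. We write $\mu\le T$ for the number of *multiplications* $x\leftarrow y\cdot z$. The space charged is $S$ alone.

We denote the class of all such programs by $\mathsf{GEN}$ and consider three subclasses.

**Restoring algorithms ($\mathsf{RES}$):** There are no catalytic cells, but the input cells may be written. This is the algebraic form of the restore model [11], with write-only output.

**Catalytic algorithms ($\mathsf{CAT}$):** The input cells are never written, and the number of catalytic cells is unrestricted. This is an algebraic form of the model of [9], with each output written once.

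**Read-only algorithms ($\mathsf{RO}$):** Both restrictions apply, so $\mathsf{RO}=\mathsf{RES}\cap\mathsf{CAT}$. This is the classical setting of time–space tradeoffs. Pebbling any division-free arithmetic circuit for $AB$ with $S$ pebbles, with arbitrary recomputation, gives a program in $\mathsf{RO}$.

The *time exponent* of a class at $\sigma$ is the infimum of the numbers $t$ such that, for all large $n$, the class contains a program with $S\le n^\sigma$ and $T\le n^t$. The *multiplicative exponent* is defined in the same way with $\mu$ in place of $T$.

## 4 The second-order expansion of a computation

This section applies to any program that restores its borrowed cells, whatever its outputs. For later use we also permit divisions $x\leftarrow y/z$ by nonzero rational functions, and count them as multiplications.

**Construction:** Choose a *base point* $\xi\in\mathbb F^N$ at which the program runs without dividing by zero. Shift the variables so that $\xi$ becomes the origin. Every value $f$ held during the computation is then a formal power series
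$$f=f^{(0)}+f^{(1)}+f^{(2)}+\cdots,$$
where $f^{(d)}$ is homogeneous of degree $d$.

**Definition 1 (Admissible base point).** The point $\xi$ is *admissible* if the linear part of every output involves only variables whose cells are never written.

For a program in $\mathsf{GEN}$, the point $\xi=0$ is admissible, because the entries of $AB$ have no linear part there.

**Properties of segments:** A *segment* is a set of consecutive instructions. When a segment starts, all $N+S$ locations may hold results of earlier work. The next lemma says that this work can save the segment at most $S$ dimensions of its output, however large $N$ is.

**Lemma 1** (Proof in Appendix A.1). *Fix an admissible base point. Consider a segment that performs $m$ multiplications and outputs $f_1,\dots,f_K$. There are a space $\Pi$, spanned by $m$ products of two linear forms, and a subspace $\Gamma\subseteq\mathbb F^K$ with $\dim\Gamma\ge K-S$, such that*
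$$\sum_{i=1}^K\gamma_i f_i^{(2)}\in\Pi\qquad\text{for all }\gamma\in\Gamma.$$
*If the segment starts at the beginning of the program, one can take $\Gamma=\mathbb F^K$.*

## 5 Partial products and their properties

We have no control over which entries a segment outputs, or over the subspace $\Gamma$. We therefore need a bound for arbitrary spaces of linear combinations of entries. For matrices of equal shape, write $\langle Z,C\rangle=\sum_{i,j}Z_{ij}C_{ij}$.

**Definition 2 (Partial product).** Let $V\subseteq\mathbb F^{g\times h}$ be a subspace. Let $A$ and $B$ be matrices of indeterminates of shapes $g\times n$ and $n\times h$. The *partial product* defined by $V$ is the space $\{\langle Z,AB\rangle:Z\in V\}$. Its rank is denoted by $R_n(V)$.

**Properties of partial products:** Up to a logarithmic loss in dimension, every space of matrices can be mapped onto a full rectangle by operations on rows and columns.

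**Lemma 2** (Proof in Appendix A.2). *Let $V\subseteq\mathbb F^{g\times h}$ have dimension $K\ge1$. There are positive integers $a,b$ and matrices $P\in\mathbb F^{a\times g}$, $Q\in\mathbb F^{h\times b}$ such that*
$$\{PZQ:Z\in V\}=\mathbb F^{a\times b}\qquad\text{and}\qquad ab\ge\frac{K}{4(1+\ln K)}.$$

Among rectangles of a given area, the square minimizes $\rho$. Taking tensor powers removes the logarithmic loss.

**Lemma 3** (Proof in Appendix A.3). *If $\dim V\ge K\ge1$, then $R_n(V)\ge\rho(\sqrt K,n,\sqrt K)$.*

## 6 Time–space bounds for algorithms in $\mathsf{GEN}$ and its subclasses

**Theorem 4.** *Let $n\ge2$, $1\le S\le n^2$ and $\sigma=\log_nS$. Over any field, a program in $\mathsf{GEN}$ that multiplies $n\times n$ matrices with $S$ work registers satisfies*
$$T\ \ge\ \mu\ \ge\ \tfrac16\,n^{\tau(\sigma)}.$$

*Proof.* Let the first segment end with the $S$-th output. Cut the rest of the program into segments with $2S$ outputs each, and ignore an incomplete last segment. This gives
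$$\nu=\Big\lfloor\frac{n^2+S}{2S}\Big\rfloor\ge1$$
disjoint segments. Since $n^2/S<2\nu+1\le3\nu$, we have $\nu\ge n^2/(3S)$.

Consider one of these segments, and let $m$ be its number of multiplications. Apply Lemma 1 at $\xi=0$. For the first segment as well as the later ones, $\dim\Gamma\ge S$.

The outputs of the segment are distinct entries of $AB$, and each equals its own quadratic part. Place the coordinates of each $\gamma\in\Gamma$ at the positions of these entries, with zeros elsewhere. This gives a subspace $V\subseteq\mathbb F^{n\times n}$ such that
$$\dim V\ge S\qquad\text{and}\qquad \langle Z,AB\rangle\in\Pi\ \text{ for all }Z\in V.$$

Each of the $m$ generators of $\Pi$ has the form
$$\big(u(A)+v(B)+w\big)\big(u'(A)+v'(B)+w'\big),$$
where $w$ and $w'$ are linear forms in the catalytic variables. Project onto the span of the monomials that consist of one entry of $A$ and one entry of $B$. This projection fixes $\langle Z,AB\rangle$ and sends the generator to $u(A)v'(B)+u'(A)v(B)$. Hence $R_n(V)\le2m$, and Lemma 3 gives
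$$m\ge\tfrac12\rho(\sqrt S,n,\sqrt S).$$

Summing over the $\nu$ segments and using (4) proves the theorem. ∎

**The space required by optimal algorithms:** Theorem 4, the lower bound in (5), and $\omega\le9/4$ together give the following.

**Corollary 5.** *Under the hypotheses of Theorem 4,*
$$T\ \ge\ \frac{n^\omega}{6}\Big(\frac{n^2}{S}\Big)^{1-\omega/3}\ \ge\ \frac{n^\omega}{6}\Big(\frac{n^2}{S}\Big)^{1/4}.$$
*In particular, every family of programs with $T\le n^{\omega+o(1)}$ has $S\ge n^{2-o(1)}$.*

The last conclusion needs only $\omega<3$.

**On the tightness of the bound:** By (4), it suffices to compute the result in square blocks of about $S$ entries, each by an optimal rectangular algorithm. The difficulty is that the two factors of such a block have about $n\sqrt S$ entries, which do not fit in the work registers. We use the following form of the construction of Dumas and Grenet [12].

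**Lemma 6** (Proof in Appendix B). *Fix integers $2\le p\le q$ and let $r=R(p,q,p)$. Let $X,Y,W$ be stored in disjoint writable locations, with shapes $p^\ell\times q^\ell$, $q^\ell\times p^\ell$ and $p^\ell\times p^\ell$. For any $\gamma\in\mathbb F$, one can perform $W\leftarrow W+\gamma XY$ and restore $X$ and $Y$ using one further register, $r^\ell$ multiplications, and $O((\ell+1)r^\ell)$ instructions.*

**Theorem 7.** *Let $0<\sigma\le2$, $x=\sigma/2$ and $\theta=2x/(1+x)$.*

*(a) The time exponents of $\mathsf{RES}$ and $\mathsf{CAT}$ at $\sigma$ are at most $\tau(\sigma)$.*

*(b) The multiplicative exponent of $\mathsf{RO}$ at $\sigma$ is at most $\tau(\sigma)$, and its time exponent is at most*
$$2-\sigma+\max\big\{\omega(x,1,x),\ \ (1-\theta)\,\omega(x,1,x)+1+x\big\}.\tag{6}$$

*Proof.* The bounds are continuous in $\sigma$. Approximating $\sigma$ from below, we may assume that $x<1$ is rational, and we may use $O(n^\sigma)$ registers.

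Fix $\varepsilon>0$. Choose integers $p,q\ge2$ with $p=q^x$ and
$$r:=R(p,q,p)=q^w,\qquad w\le\omega(x,1,x)+\varepsilon.$$
Note that $r\ge pq\ge p^2$. The constants below may depend on $p$ and $q$.

**Case $\mathsf{RES}$:** Let $L=\lfloor\log_qn\rfloor$ and $k=p^L=\Theta(n^x)$. Cover the result by $\lceil n/k\rceil^2$ blocks of shape $k\times k$. Blocks at the border may overlap, and an entry is output only with the first block that contains it.

For each block, clear an array $W$ of $k^2$ work registers. We add to $W$ the product of the corresponding $k\times n$ strip of $A$ and $n\times k$ strip of $B$, and then output the block.

To form this product, write $n$ in base $q$. This divides the inner indices into intervals, with fewer than $q$ intervals of length $q^\ell$ for each $0\le\ell\le L$. The contribution of an interval of length $q^\ell$ consists of $p^{2(L-\ell)}$ products of the shape in Lemma 6. Perform each of them directly on the input cells. The cost per block is
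$$O\Big(\sum_{\ell=0}^Lp^{2(L-\ell)}(\ell+1)r^\ell\Big)=O(L^2r^L)=O(n^w\log^2n).$$
The program uses $k^2+1$ registers and takes time $O(n^{2-\sigma+w}\log^2n)$.

**Case $\mathsf{CAT}$:** Use the same decomposition. For a product $XY$ of read-only submatrices, take catalytic arrays of the same shapes, with contents $X_0$ and $Y_0$. Then
$$XY=(X_0+X)(Y_0+Y)-(X_0+X)Y_0-X_0(Y_0+Y)+X_0Y_0.$$
Adding or subtracting $X$ and $Y$ puts each of the four pairs of factors into the catalytic arrays. Four applications of Lemma 6 therefore add $XY$ to $W$, after which we return the arrays to $X_0$ and $Y_0$. The time grows by a constant factor.

**Case $\mathsf{RO}$:** Now let $L=\lceil\log_qn\rceil$, $k=p^L$ and $\ell=\lfloor\theta L\rfloor$. Treat entries outside $A$ and $B$ as the constant zero. Each of the $\lceil n/k\rceil^2$ output blocks is the product of a $p^L\times q^L$ strip and a $q^L\times p^L$ strip. We again accumulate it in an array $W$.

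Divide the strips into submatrices of shapes $p^\ell\times q^\ell$ and $q^\ell\times p^\ell$. Apply the $(L-\ell)$-th tensor power of the rank-$r$ algorithm to these submatrices. It has $r^{L-\ell}$ products $X_sY_s$, where $X_s$ and $Y_s$ are linear combinations of the submatrices of the first and second strip. Each $p^\ell\times p^\ell$ submatrix of the output block is a linear combination of these products.

For each $s$ in turn, do the following.

1. Form $X_s$ and $Y_s$ in work registers by scanning both strips. This takes $O(n^{1+x})$ instructions.
2. Compute $X_sY_s$ into a cleared work array by Lemma 6.
3. Add the required multiple of $X_sY_s$ to each submatrix of $W$. This takes $O(k^2)$ instructions.

Since $(pq)^\ell\le q^{(1+x)\theta L}=k^2$, the space is $O(k^2)=O(n^\sigma)$. Each output block takes $r^L=O(n^w)$ multiplications, and time
$$O\big(Lr^L+r^{L-\ell}n^{1+x}\big)=O\big(n^w\log n+n^{(1-\theta)w+1+x}\big).$$
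There are $O(n^{2-\sigma})$ blocks.

In all three cases, letting $\varepsilon\to0$ completes the proof. ∎

**Theorem 8.** *Over every field, the following hold.*

*(a) For all $0<\sigma\le2$, the time exponents of $\mathsf{GEN}$, $\mathsf{RES}$ and $\mathsf{CAT}$, and the multiplicative exponent of $\mathsf{RO}$, equal $\tau(\sigma)$.*

*(b) If $\omega>2$, the time exponent of $\mathsf{RO}$ equals $\tau(\sigma)$ on $[\sigma_0,2]$, where $\sigma_0=2/(\sqrt{2\omega}-1)<2$. If $\omega=2$, it equals $\tau(\sigma)$ on all of $(0,2]$.*

*(c) The time exponent of $\mathsf{RO}$ is at most $3-\sigma/2+\sigma^2/16$ for $1.68\le\sigma\le2$, and at most $3-0.395\,\sigma$ for $0<\sigma\le1.68$.*

*Proof.* All the lower bounds follow from Theorem 4. Part (a) then follows from Theorem 7.

(b) Expression (6) equals $\tau(\sigma)$ whenever $(1+x)^2\le2x\,\omega(x,1,x)$. Since $\omega(x,1,x)\ge\omega(x,x,x)=x\omega$, this holds if $1+x\le\sqrt{2\omega}\,x$, which is the condition $\sigma\ge\sigma_0$. If $\omega=2$, then (5) gives $\tau(\sigma)=3-\sigma/2$, which blocking attains.

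(c) Expression (6) is nondecreasing in $\omega(x,1,x)$, so we may substitute the bound (3). After this substitution, the first term attains the maximum exactly when $x^2+x^3/2\ge1$. This holds for $x\ge0.84$ and gives the first bound.

For $\sigma<1.68$, let $n'=\lfloor n^{\sigma/1.68}\rfloor$. Take the read-only routine from Theorem 7 for order $n'$ and $x=0.84$. It adds a $k\times n'$ by $n'\times k$ product to $W$, using $O(k^2)=O(n^\sigma)$ registers. Call it $\lceil n/n'\rceil$ times for each $k\times k$ block of $AB$, and then output that block.

The time is $O((n/n')^3)$ times the bound for order $n'$. That bound has exponent $3-0.84+0.1764=3-0.395\cdot1.68$ in $n'$, so the resulting exponent in $n$ is $3-0.395\,\sigma$. As before, the constant factor in the space is absorbed by approximating $\sigma$ from below. ∎

Both bounds in (c) are below $3-3\sigma/8$ for $0<\sigma<2$. Moreover, if $\omega>2$, then $\tau(\sigma)$ is strictly smaller than the exponent $3-\sigma(3-\omega)/2$ of blocking for every $0<\sigma<2$. Otherwise the convex function $\omega(x,1,x)-1-x$ would meet its chord $(\omega-2)x$ at an interior point of $[0,1]$. It would then coincide with the chord, contradicting (3) for small $x$.

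**Generalization to divisions, branching and inversion:** Let $\mathbb F$ be infinite, and allow divisions in programs of $\mathsf{CAT}$, and hence of $\mathsf{RO}$.

**Theorem 9.** *For these programs, with divisions counted as multiplications:*

*(a) The bound of Theorem 4 holds.*

*(b) If $n\le S=n^\sigma\le n^2/3$, then outputting the inverse of an $n\times n$ matrix of indeterminates takes $\Omega(n^{\tau(\sigma)})$ multiplications. Consequently, inversion in time $n^{\omega+o(1)}$ requires $n^{2-o(1)}$ registers.*

*Proof.* Since $\mathbb F$ is infinite, there is a base point at which no divisor vanishes. It is admissible because the outputs depend only on the input cells, which are never written. Around any base point, the quadratic part of $(AB)_{ij}$ is the same bilinear form in the shifted variables. The proof of Theorem 4, applied to these quadratic parts, gives (a). Part (b) is proved in Appendix A.4. ∎

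For inversion in time $n^{\omega+o(1)}$, the tradeoff $TS=\Omega(n^4)$ gives only $S\ge n^{4-\omega-o(1)}$.

Theorem 9 also bounds the worst-case cost of finite computation trees with zero tests, or with sign tests over $\mathbb R$. In such a tree, some path is followed on a Zariski-dense set of initial contents. Along that path, the output and restoration conditions hold as identities of rational functions, so the path is a program of the kind above.

## 7 Conclusion

The number of multiplications needed to multiply matrices in space $n^\sigma$ has exponent exactly $2-\sigma+\omega(\sigma/2,1,\sigma/2)$. The same exponent gives the total time in the restore and catalytic models, and in the read-only model near $\sigma=2$. In all these models, the optimal running time requires almost quadratic workspace.

Two questions remain open. The first is the total time of read-only algorithms for small $\sigma$, where our algorithm is limited by repeated scans of the input. The second is whether a comparable bound holds for Boolean computation, where the expansion of Section 4 is unavailable.

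## Appendix A: Proofs of technical lemmas

### A.1 Proof of Lemma 1

Let $s_1,\dots,s_{N+S}$ be the contents of the locations when the segment starts. For $\lambda\in\mathbb F^{N+S}$, define
$$\Lambda_1(\lambda)=\sum_j\lambda_js_j^{(1)},\qquad\Lambda_2(\lambda)=\sum_j\lambda_js_j^{(2)}.$$
Let $\Pi$ be spanned by one product $g^{(1)}h^{(1)}$ for each multiplication $f=gh$ in the segment, and one product $f^{(1)}h^{(1)}$ for each division $f=g/h$.

We claim that for every value $f$ held during the segment there is a $\lambda$ with
$$f^{(1)}=\Lambda_1(\lambda)\qquad\text{and}\qquad f^{(2)}-\Lambda_2(\lambda)\in\Pi.\tag{7}$$
For an initial value $s_j$, take the $j$-th unit vector. Suppose next that $g$ and $h$ satisfy (7) with vectors $\lambda_g$ and $\lambda_h$.

- If $f=\alpha g+\beta h+\gamma$, take $\alpha\lambda_g+\beta\lambda_h$.
- If $f=gh$, take $h^{(0)}\lambda_g+g^{(0)}\lambda_h$. This works because
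$$f^{(1)}=h^{(0)}g^{(1)}+g^{(0)}h^{(1)},\qquad f^{(2)}=h^{(0)}g^{(2)}+g^{(0)}h^{(2)}+g^{(1)}h^{(1)}.$$
- If $f=g/h$, then $h^{(0)}\ne0$. The same formulas applied to $g=fh$ show that we can take $(\lambda_g-f^{(0)}\lambda_h)/h^{(0)}$.

This proves the claim by induction.

Now apply the claim to the segment that has the same starting point and continues to the end of the program. The maps $\Lambda_1$ and $\Lambda_2$ are unchanged. Every borrowed cell is eventually restored, so each of the $N$ shifted variables lies in the image of $\Lambda_1$. Thus $\Lambda_1$ has rank $N$, and
$$\dim\ker\Lambda_1=S.$$

Return to the original segment, and choose a vector $\lambda^i$ satisfying (7) for each output $f_i$. If cell $j$ is never written, then $s_j^{(1)}$ is its shifted variable and $s_j^{(2)}=0$. By admissibility, $f_i^{(1)}$ is a linear combination of such variables. Subtract the corresponding combination of unit vectors from $\lambda^i$. This leaves $\Lambda_2(\lambda^i)$ unchanged, so afterwards
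$$\lambda^i\in\ker\Lambda_1\qquad\text{and}\qquad f_i^{(2)}-\Lambda_2(\lambda^i)\in\Pi.$$

Let $\Gamma=\{\gamma\in\mathbb F^K:\sum_i\gamma_i\lambda^i=0\}$. The vectors $\lambda^i$ lie in a space of dimension $S$, so $\dim\Gamma\ge K-S$. For $\gamma\in\Gamma$ the terms involving $\Lambda_2$ cancel, and $\sum_i\gamma_if_i^{(2)}\in\Pi$.

At the beginning of the program $\Lambda_2=0$. In that case every $f_i^{(2)}$ lies in $\Pi$. ∎

### A.2 Proof of Lemma 2

For $1\le i\le g+1$, let $V_i$ consist of the matrices in $V$ whose first $i-1$ rows vanish. For $i\le g$, let $U_i\subseteq\mathbb F^h$ be the space of $i$-th rows of matrices in $V_i$. Taking the $i$-th row maps $V_i$ onto $U_i$ with kernel $V_{i+1}$. Hence $\sum_i\dim U_i=K$.

List the nonzero dimensions in nonincreasing order as $d_1\ge d_2\ge\cdots$. There are at most $K$ of them. Choose $t$ to maximize $td_t$, and put $b=d_t$. Then
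$$K=\sum_jd_j\le tb\sum_{j=1}^K\frac1j\le tb\,(1+\ln K).$$
Let $I_0$ be a set of $t$ indices $i$ with $\dim U_i\ge b$.

We next find $Q\in\mathbb F^{h\times b}$ such that $U_iQ=\mathbb F^b$ for at least $t/4$ indices $i\in I_0$. For each $i\in I_0$, let $M_i$ be a $b\times h$ matrix whose rows are independent vectors of $U_i$. It suffices to make $M_iQ$ invertible.

- If $\mathbb F$ is infinite, each $\det(M_iQ)$ is a nonzero polynomial in the entries of $Q$. Some $Q$ therefore works for all $i\in I_0$.
- If $\mathbb F$ is finite, choose $Q$ uniformly at random. Each $M_iQ$ is then uniform, and it is invertible with probability at least $\prod_{j\ge1}(1-2^{-j})>1/4$. By averaging, some $Q$ works for at least $t/4$ indices.

Let $I$ be the set of these indices, and put $a=|I|$. Then $ab\ge K/(4(1+\ln K))$. Let $P$ select the rows in $I$, in increasing order.

For each $i\in I$ and $1\le j\le b$, there is a $Z\in V_i$ whose $i$-th row is mapped by $Q$ to the $j$-th unit vector. In row-major order, the first nonzero entry of $PZQ$ is then in the row indexed by $i$ and in column $j$. These $ab$ matrices have distinct leading positions, so they are linearly independent. They therefore span $\mathbb F^{a\times b}$. ∎

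### A.3 Proof of Lemma 3

Since $\rho$ is nondecreasing, we may assume $K=\dim V$. Take $a,b,P,Q$ from Lemma 2, and note that $ab\le K$. Substitute $A=P^{\mathsf T}A'$ and $B=B'Q^{\mathsf T}$, where $A'$ is $a\times n$ and $B'$ is $n\times b$. Then
$$\langle Z,AB\rangle=\langle PZQ,A'B'\rangle.$$
As $Z$ ranges over $V$, these forms include every entry of $A'B'$. A linear substitution does not increase rank. By (2),
$$R_n(V)\ \ge\ R(a,n,b)\ \ge\ \rho(\sqrt{ab},n,\sqrt{ab})\ \ge\ \frac{\rho(\sqrt K,n,\sqrt K)}{4(1+\ln K)}.\tag{8}$$

Let $r=R_n(V)$. Expanding a basis of $V$ gives linear forms $w_s,u_s,v_s$ such that
$$\langle Z,AB\rangle=\sum_{s=1}^rw_s(Z)\,u_s(A)\,v_s(B)\qquad(Z\in V).$$
Let $V^{\otimes t}\subseteq\mathbb F^{g^t\times h^t}$ be the span of the Kronecker products of $t$ elements of $V$. It has dimension $K^t$. Moreover,
$$\Big\langle\bigotimes_{j=1}^tZ_j,\ \Big(\bigotimes_{j=1}^tA_j\Big)\Big(\bigotimes_{j=1}^tB_j\Big)\Big\rangle=\prod_{j=1}^t\langle Z_j,A_jB_j\rangle.$$
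The $t$-th tensor power of the decomposition thus computes $\langle Z,AB\rangle$ whenever $Z$, $A$ and $B$ are such Kronecker products. By trilinearity, it does so for all $Z\in V^{\otimes t}$ and all $A,B$ of the corresponding shapes. Hence $R_{n^t}(V^{\otimes t})\le r^t$.

Applying (8) to $V^{\otimes t}$ and using (2), we obtain
$$r^t\ge\frac{\rho(\sqrt K,n,\sqrt K)^t}{4(1+t\ln K)}.$$
Take $t$-th roots and let $t\to\infty$. ∎

### A.4 Proof of Theorem 9(b)

Assume $n\ge16$. Choose an admissible base point at which the input matrix $X$ has an invertible value $X_0$. Write $X=X_0(I-Y)$, which is an invertible linear change of the shifted variables. The quadratic part of $X^{-1}$ is $Y^2X_0^{-1}$, and
$$\langle Z,Y^2X_0^{-1}\rangle=\langle Z(X_0^{-1})^{\mathsf T},Y^2\rangle.$$

The program contains $\lfloor n^2/(3S)\rfloor\ge n^2/(6S)$ disjoint segments with $3S$ outputs each. Consider one with $m$ multiplications. Lemma 1 and the identity above give a subspace $V\subseteq\mathbb F^{n\times n}$ of dimension at least $2S$ such that $\langle Z,Y^2\rangle\in\Pi$ for all $Z\in V$.

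Choose a set $E$ of $\dim V$ positions such that restriction to $E$ maps $V$ onto $\mathbb F^E$. At least $2S-n\ge S$ of these positions are off the diagonal.

Choose uniformly at random three disjoint sets $I_1,I_2,I_3\subseteq\{1,\dots,n\}$, each of size $n'=\lfloor n/3\rfloor\ge n/4$. An off-diagonal position lies in $I_1\times I_3$ with probability $n'^2/(n(n-1))\ge1/16$. Fix a choice for which $|E\cap(I_1\times I_3)|\ge S/16$. The restriction $V'$ of $V$ to $I_1\times I_3$ then has dimension at least $S/16$.

Substitute $A$ for the block $I_1\times I_2$ of $Y$, substitute $B$ for the block $I_2\times I_3$, and set all other entries to zero. Then $Y^2$ equals $AB$ on $I_1\times I_3$ and vanishes elsewhere. The substitution is made in identities between quadratic forms, so no division is involved.

As in the proof of Theorem 4, we get $R_{n'}(V')\le2m$. By Lemma 3 and (2),
$$2m\ \ge\ \rho(\sqrt S/4,\ n/4,\ \sqrt S/4)\ \ge\ \tfrac1{64}\,\rho(\sqrt S,n,\sqrt S).$$
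Summing over the segments gives $\mu\ge n^{\tau(\sigma)}/768$.

The statement about time $n^{\omega+o(1)}$ follows from (5), since a program with fewer than $n$ registers can be regarded as having $n$. ∎

## Appendix B: In-place accumulation of a rectangular product

We prove Lemma 6 by the method of [12, Algorithm 2].

Divide $X$, $Y$ and $W$ into $p\times q$, $q\times p$ and $p\times p$ arrays of blocks $X_i$, $Y_j$ and $W_e$. A bilinear algorithm of rank $r$ is valid on blocks, and gives
$$(XY)_e=\sum_{s=1}^r\kappa_s\,w_{s,e}\Big(\sum_iu_{s,i}X_i\Big)\Big(\sum_jv_{s,j}Y_j\Big).$$
Since $r$ is minimal, none of the vectors $u_s,v_s,w_s$ is zero. By adjusting the scalar $\kappa_s$, we may assume that $u_{s,i(s)}=v_{s,j(s)}=w_{s,e(s)}=1$ for some indices $i(s),j(s),e(s)$.

**Procedure** $\mathrm{Acc}(\ell,\gamma,X,Y,W)$. If $\ell=0$, compute $XY$ in the extra register and add $\gamma$ times this value to $W$. Otherwise, for $s=1,\dots,r$:

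1. Add $\sum_{i\ne i(s)}u_{s,i}X_i$ to $X_{i(s)}$, and add $\sum_{j\ne j(s)}v_{s,j}Y_j$ to $Y_{j(s)}$, one term at a time.
2. For each $e\ne e(s)$, subtract $w_{s,e}W_{e(s)}$ from $W_e$.
3. Call $\mathrm{Acc}(\ell-1,\ \gamma\kappa_s,\ X_{i(s)},\ Y_{j(s)},\ W_{e(s)})$.
4. For each $e\ne e(s)$, add $w_{s,e}W_{e(s)}$ to $W_e$.
5. Undo step 1.

By induction, step 3 restores its two factors and increases $W_{e(s)}$ by
$$\Delta_s=\gamma\kappa_s\Big(\sum_iu_{s,i}X_i\Big)\Big(\sum_jv_{s,j}Y_j\Big),$$
where $X_i$ and $Y_j$ denote the original blocks. Steps 2 and 4 together increase each other $W_e$ by $w_{s,e}\Delta_s$. Step 5 restores $X$ and $Y$. After all $r$ iterations, $W$ has increased by $\gamma XY$.

The extra register is used only at level $0$, and there are $r^\ell$ multiplications. The number $t_\ell$ of instructions satisfies $t_0=2$ and $t_\ell\le r\,t_{\ell-1}+O((pq)^\ell)$. Since $pq\le r$, this gives $t_\ell=O((\ell+1)r^\ell)$. ∎
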